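\documentclass[a4paper]{amsart}
\usepackage{amssymb,a4wide}

\newtheorem{cor}{Corollary}[section]
\newtheorem{theorem}[cor]{Theorem}
\newtheorem{prop}[cor]{Proposition}
\newtheorem{lemma}[cor]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[cor]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[cor]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\bS}{\mathrm S}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Spin}{\mathrm{Spin}}
\renewcommand{\O}{\mathrm O}
\newcommand{\U}{\mathrm U}
\newcommand{\cF}{\mathcal F}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\vcd}{\mathrm{vcd}}

\title[Holomorphic space forms]{Holomorphic space forms and Anosov groups of maximal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider projective Anosov subgroups of $\SO(2n,\C)$, $n\geq 3$. Their virtual cohomological dimension is at most $2n-1$, and we prove that equality holds only for uniform lattices of $\SO(2n-1,1)$. Nothing is assumed about the abstract group or the regularity of its limit set. One dimension lower, Gromov--Thurston manifolds give many groups which are not lattices.

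Through triality, it follows that every compact quotient of the complex sphere $\O(8,\C)/\O(7,\C)$ is standard. This completes the classification, up to finite covers, of closed complete holomorphic Riemannian manifolds of constant non-zero curvature.

The proof bounds the size of the limit set from below by a period of a holomorphic volume form, and from above by the volume of a space of isotropic subspaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

A compact quotient $\Gamma\backslash G/H$ of a reductive homogeneous space is \emph{standard} when $\Gamma$ is virtually a uniform lattice in a connected subgroup of $G$ acting properly on $G/H$. For a long time, all known compact quotients had the fundamental group of a standard one. The picture changed with the quasifuchsian anti-de Sitter manifolds of Lee--Marquis \cite{LM} and Monclair--Schlenker--Tholozan \cite{MST}. The latter authors showed that Gromov--Thurston $d$-manifolds with cone angle larger than $2\pi$ have Anosov representations into $\O(d,2)$. For even $d\geq4$ they obtained compact quotients of $\O(d,2)/\U(d/2,1)$ by groups which are not lattices in any Lie group.

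It is natural to ask which other geometries contain such exotic groups. In corank one, Kassel and Tholozan \cite{KT} reduced this to a question about Anosov subgroups whose dimension is as large as possible. Here we answer that question for the complex orthogonal groups $\SO(2n,\C)$, and we find complete rigidity.

\subsection{Anosov subgroups of maximal dimension}

We denote by $P_1$ the stabilizer of an isotropic line, and by $\vcd$ the virtual cohomological dimension. The definition of a $P_1$-Anosov subgroup is recalled in Section \ref{ss:anosov}. Our main result is the following.

\begin{theorem}\label{tm:main}
Let $n\geq 3$ and let $\Gamma\subset\SO(2n,\C)$ be a $P_1$-Anosov subgroup. Then $\vcd(\Gamma)\leq 2n-1$. Equality holds if and only if $\Gamma$ is conjugate to a uniform lattice of $\SO(2n-1,1)$.
\end{theorem}

The inequality is elementary, and the content of the theorem is the equality case. It is a statement of Mostow type in which the lattice is part of the conclusion. The group is a priori an arbitrary hyperbolic group, possibly Zariski dense, and its limit set is a priori only a H\"older sphere.

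\begin{remark}
The groups of \cite{MST} in $\SO(2n-2,2)\subset\SO(2n,\C)$ have dimension $2n-2$, so rigidity fails as soon as the dimension drops by one. The statement also fails for $n=2$, because of the uniform lattices of $\SO(3,\C)\subset \SO(4,\C)$. For $n=3$, it says that a $P_2$-Anosov subgroup of $\SL(4,\C)$ of dimension $5$ is virtually a lattice in the special linear group of rank two over the quaternions.
\end{remark}

Fundamental groups of Gromov--Thurston manifolds of dimension $d\geq4$ are not lattices in $\SO(d,1)$ \cite{GT}. In odd dimension, the size of the representations of \cite{MST} is therefore optimal among orthogonal ones, even over $\C$.

\begin{cor}
Let $M$ be a Gromov--Thurston manifold of odd dimension $d\geq 5$ with cone angle larger than $2\pi$. Then $\pi_1(M)$ has no $P_1$-Anosov representation into $\SO(d+1,\C)$.
\end{cor}

\subsection{Compact quotients of complex spheres}

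A \emph{holomorphic Riemannian metric} is a holomorphic field of non-degenerate quadratic forms on a complex manifold. In dimension $N\geq2$, the simply connected model of constant non-zero curvature is, up to scaling, the complex sphere
\[\bS^N_\C=\{z\in\C^{N+1}\mid z_1^2+\cdots+z_{N+1}^2=1\}=\O(N+1,\C)/\O(N,\C)~.\]
A manifold of constant non-zero curvature is \emph{complete} if it is a quotient of this model.

Kassel, Morita and Tholozan \cite{KMT} proved that $\bS^N_\C$, $N\geq 2$, has no compact quotient unless $N=3$ or $N=7$. In dimension $3$, Ghys \cite{Ghys} discovered non-standard quotients, and all compact quotients have since been described \cite{Kassel,GK}. In dimension $7$, Kobayashi and Yoshino \cite{KY} found standard ones: through a half-spin representation, $\Spin(7,1)$ acts transitively on $\bS^7_\C$ with compact stabilizer $\mathrm G_2$. We show that there are no others.

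\begin{theorem}\label{tm:sphere}
Let $\Gamma\subset\O(8,\C)$ be a discrete subgroup acting properly discontinuously and cocompactly on $\bS^7_\C$. Then a finite index subgroup of $\Gamma$ is conjugate to a uniform lattice of $\Spin(7,1)$.
\end{theorem}

This was the missing case of the following classification.

\begin{cor}\label{cor:classification}
Let $M$ be a closed complete holomorphic Riemannian manifold of dimension $N\geq2$ and constant non-zero curvature. Up to a finite cover and a rescaling, one of the following holds.
\begin{enumerate}
\item $N=3$, and $M$ is the quotient of $\SL(2,\C)$ by the action $g\mapsto \gamma\, g\,\rho(\gamma)^{-1}$ of a uniform lattice $\Gamma$, where $\rho:\Gamma\to\SL(2,\C)$ is a representation admitting an equivariant $k$-Lipschitz map $\HH^3\to\HH^3$ with $k<1$.
\item $N=7$, and $M=\Gamma\backslash\Spin(7,1)/\mathrm G_2$ for a uniform lattice $\Gamma$. In particular $M$ is an $\bS^7$-bundle over a closed hyperbolic $7$-manifold.
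\end{enumerate}
\end{cor}

\subsection{Domains of discontinuity}

Let $\cF$ be the space of maximal isotropic subspaces of $\C^{2n}$. Guichard and Wienhard \cite{GW} showed that a $P_1$-Anosov subgroup $\Gamma$ acts properly and cocompactly on the open set $\mathcal D_\Gamma\subset\cF$ of subspaces containing no point of its limit set. This produces a compact complex orbifold, provided that $\mathcal D_\Gamma$ is not empty.

\begin{cor}\label{cor:domain}
For $n\geq3$, the domain $\mathcal D_\Gamma$ is empty if and only if $\Gamma$ is conjugate to a uniform lattice of $\SO(2n-1,1)$.
\end{cor}

\subsection{Relation with earlier work}

Dimension bounds for Anosov subgroups appear in \cite{GW,CT,KT}, and our proof of the inequality in Theorem \ref{tm:main} follows the same lines. The rigidity statements closest to ours assume that the limit set is regular, see for instance \cite{GM,Bogachev}. Here regularity has to be proved, by comparing two estimates for the Gromov quasi-distance $\delta$ studied by Dey and Kapovich \cite{DK}.

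The upper estimate comes from the volume of disjoint shadows in $\cF$. It is in the spirit of the work of Pozzetti--Sambarino--Wienhard \cite{PSW} on Lipschitz limit sets. The lower estimate is, to our knowledge, new. A holomorphic volume form has a non-zero period along the limit set, and the complex volume of a simplex is controlled by the $\delta$-lengths of its edges, however distorted the simplex may be. The two estimates have the same exponent, which forces a point of differentiability. We then zoom in at that point, as in the arguments of Mostow \cite{Mostow} and Tukia \cite{Tukia}.

Our method has limits. It does not settle the equality case in $\SO(2n+1,\C)$, nor Kobayashi's conjecture on real pseudo-Riemannian space forms. We also do not know whether completeness is automatic in Corollary \ref{cor:classification}.

\subsection{Outline of the paper}

Section \ref{sc:limit} describes the topology of a limit set of maximal dimension, and Section \ref{sc:zoom} its self-similarity. The lower estimate is proved in Section \ref{sc:period}. In Section \ref{sc:volume} we prove the upper estimate and find a point of differentiability. Theorem \ref{tm:main} is proved in Section \ref{sc:rigidity}, and Section \ref{sc:clifford} contains the applications.

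\section{Limit sets in the complex quadric}\label{sc:limit}

Throughout the paper, $n\geq3$ and $m=2n-2$.

\subsection{The quadric and its affine charts}\label{ss:charts}

We equip $V=\C^{2n}$ with the bilinear form $\langle u,v\rangle=\sum u_iv_i$ and with the usual Hermitian norm. Set $G=\SO(2n,\C)$ and $K=\O(2n)$. Let $Q\subset\mathbf P(V)$ be the quadric of isotropic lines, which has complex dimension $m$. We write $\hat z$ for a non-zero vector on a line $z\in Q$. The space $\cF$ has two components, each of real dimension $n(n-1)$. We fix $K$-invariant K\"ahler metrics on $Q$ and $\cF$, and denote the distance on $Q$ by $\dist$.

Choose a unitary basis $e_{\pm1},\ldots,e_{\pm n}$ with $\langle e_i,e_{-i}\rangle=1$, all other products being zero. Every $g\in G$ can be written
\begin{equation}\label{eq:cartan}
g=k\,t\,k',\qquad k,k'\in K,\qquad t\,e_{\pm i}=e^{\pm\mu_i(g)}e_{\pm i},\qquad \mu_1(g)\geq\cdots\geq\mu_n(g)\geq0~.
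\end{equation}
In particular $\|g\|=\|g^{-1}\|=e^{\mu_1(g)}$.

Let $x,y\in Q$ have lifts with $\langle\hat x,\hat y\rangle=1$. Set $E=\{\hat x,\hat y\}^\perp\simeq\C^m$, and $q(z)=\frac12\langle z,z\rangle$ for $z\in E$. The map
\[z\longmapsto[\hat y+z-q(z)\hat x]\]
identifies $E$ with $Q\setminus x^\perp$, and we call it the \emph{chart associated to $(x,y)$}. The point $y$ is its origin. The lifts in this formula satisfy
\begin{equation}\label{eq:chart}
\langle\hat z,\hat w\rangle=-q(z-w)~.
\end{equation}
Two charts with the same $x$ differ by an affine map which multiplies $q(z-w)$ by a constant.

The elements of $\cF$ which do not contain $x$ appear in the chart as the affine subspaces directed by a maximal isotropic subspace of $E$. Given such a direction $B\subset E$, we set $Y=E/B\simeq\C^{n-1}$ and denote by $p:E\to Y$ the projection. A point $a\in Y$ defines an element $W_a\in\cF$. In this way $Y$ becomes a Zariski open subset of a projective subvariety of $\cF$.

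\subsection{Anosov subgroups}\label{ss:anosov}

\begin{defi}
A finitely generated subgroup $\Gamma\subset G$ is \emph{$P_1$-Anosov} if there exist $c,C>0$ such that $\mu_1(g)-\mu_2(g)\geq c|g|-C$ for all $g\in\Gamma$, where $|g|$ is the word length.
\end{defi}

By \cite{KLP,BPS}, this is equivalent to the definition of \cite{GW}. We will use the following standard facts, for $\Gamma$ infinite.
\begin{itemize}
\item The group $\Gamma$ is Gromov hyperbolic, and its boundary embeds equivariantly in $Q$. The image $\Lambda$ is the \emph{limit set}. It is \emph{transverse}, meaning that two distinct points of $\Lambda$ are never orthogonal.
\item An element of infinite order has a unique eigenvalue of largest modulus and a unique one of smallest modulus. Both are simple, and the two eigenlines belong to $\Lambda$.
\item As for any hyperbolic group, the action on distinct triples of $\Lambda$ is cocompact, and $\vcd(\Gamma)=\dim\Lambda+1$, where $\dim$ is the covering dimension \cite{BM}.
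\end{itemize}

\begin{prop}\label{pr:sphere}
We have $\dim\Lambda\leq m$. If equality holds, then $\Lambda$ is homeomorphic to $\bS^m$, every $W\in\cF$ contains exactly one point $\pi(W)$ of $\Lambda$, and $\pi:\cF\to\Lambda$ is continuous and equivariant.
\end{prop}

\begin{proof}
Take a chart with $x\in\Lambda$. By transversality it contains $\Lambda\setminus\{x\}$, and by \eqref{eq:chart} the projection $p$ is injective on this set. So every compact subset of $\Lambda\setminus\{x\}$ embeds in $Y\simeq\R^m$, and the countable sum theorem gives $\dim\Lambda\leq m$.

In case of equality, one of these compact sets has dimension $m$, so its image contains an open ball \cite[Chapter IV]{HW}. The preimage of this ball is an open subset of $\Lambda$ homeomorphic to $\R^m$. The boundary of a hyperbolic group with this property is an $m$-sphere \cite[Theorem 4.4]{KB}.

Let $\cF'$ be a component of $\cF$. The pairs $(z,W)\in\Lambda\times\cF'$ with $z\subset W$ form a bundle over $\Lambda$ whose fiber is a closed manifold of dimension $(n-1)(n-2)$. The total space is thus a closed manifold of dimension $n(n-1)$. Its projection to $\cF'$ is injective by transversality, hence a homeomorphism by invariance of domain.
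\end{proof}

From now until the end of Section \ref{sc:rigidity}, we assume that $\dim\Lambda=m$. In a chart with $x\in\Lambda$, the set $\Lambda\setminus\{x\}$ is then the image of the continuous section
\[s:Y\to E~,\qquad s(a)=\pi(W_a)~,\]
of the projection $p$.

\subsection{A holomorphic linking form}

Take a chart with $x,y\in\Lambda$, and set $Y^*=Y\setminus\{0\}$ and $U=\{z\in E\mid q(z)\neq0\}$. By transversality, $s$ maps $Y^*$ into $U$. Let $dz$ be a complex volume form on $E$, normalized by
\begin{equation}\label{eq:gram}
dz(v_1,\ldots,v_m)^2=\det\big(\langle v_i,v_j\rangle\big)~,
\end{equation}
and let $\mathcal E$ be the holomorphic Euler vector field of $E$. On $U$ we consider the holomorphic forms
\[\eta=\frac{\iota_{\mathcal E}\,dz}{q^{n-1}}~,\qquad\Omega=\frac{dz}{q^{n-1}}~.\]
We have $dq\wedge\iota_{\mathcal E}dz=2q\,dz$ and $d(\iota_{\mathcal E}dz)=m\,dz$. Since $m=2(n-1)$, this gives
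\begin{equation}\label{eq:forms}
d\eta=0~,\qquad\Omega=\frac12\,\frac{dq}q\wedge\eta~.
\end{equation}

\begin{lemma}\label{lm:linking}
The class $s^*[\eta]\in\mathrm H^{m-1}(Y^*,\C)$ is not zero.
\end{lemma}

\begin{proof}
Choose coordinates $(a,b)\in\C^{n-1}\times\C^{n-1}$ on $E$ such that $q=\sum a_ib_i$ and $p(a,b)=a$. The map $(p,q):U\to Y^*\times\C^*$ is a bundle with affine fibers, hence a homotopy equivalence. Since $n\geq3$, the space $Y^*$ is simply connected, so every map $Y^*\to\C^*$ is null-homotopic. All sections of $p:U\to Y^*$ are therefore homotopic as maps to $U$.

We may thus replace $s$ by $a\mapsto(a,\bar a)$. Its image lies in a real form of $E$, on which $dz$ is a non-zero multiple of the Lebesgue form. On the unit sphere of this real form, $\eta$ is a non-zero constant multiple of the volume form.
\end{proof}

\begin{cor}\label{cor:span}
The limit set spans $V$.
\end{cor}

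\begin{proof}
Suppose that $\Lambda\subset v^\perp$ with $v\neq0$. Then $v\in E$, and $s$ takes values in the linear hyperplane $v^\perp\cap E$. The field $\mathcal E$ is tangent to this hyperplane, so $\eta$ restricts to zero on it. This contradicts Lemma \ref{lm:linking}.
\end{proof}

\section{Self-similarity of the limit set}\label{sc:zoom}

We write $f\lesssim f'$ if $f\leq Cf'$ for a constant $C$ depending only on $\Gamma$ and on the choices fixed along the way, and $f\asymp f'$ if both inequalities hold. For $z,w\in\Lambda$ and $g\in G$, set
\[\delta(z,w)=\left(\frac{|\langle\hat z,\hat w\rangle|}{\|\hat z\|\,\|\hat w\|}\right)^{1/2}\in[0,1]~,\qquad\rho_g(w)=\frac{\|g^{-1}\hat w\|}{\|\hat w\|}~.\]
For $g\in\Gamma$ we then have
\begin{equation}\label{eq:conformal}
\delta(g^{-1}z,g^{-1}w)^2=\frac{\delta(z,w)^2}{\rho_g(z)\rho_g(w)}~.
\end{equation}
The function $\delta$ is continuous and vanishes exactly on the diagonal. By compactness, $\delta(z,w)$ is small if and only if $\dist(z,w)$ is small, uniformly. On a bounded subset of a chart, \eqref{eq:chart} gives
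\begin{equation}\label{eq:deltaq}
\delta(z,w)^2\asymp|q(z-w)|~.
\end{equation}
We set $B(z,r)=\{w\in\Lambda\mid\delta(z,w)<r\}$, and we fix $c_0>0$ such that every $z\in\Lambda$ satisfies $\delta(z,w)\geq c_0$ for some $w\in\Lambda$.

\begin{lemma}\label{lm:triangle}
There exists $C_0\geq1$ such that $\delta(z,w)\leq C_0\max\big(\delta(z,u),\delta(u,w)\big)$ for all $z,w,u\in\Lambda$.
\end{lemma}

\begin{proof}
We may assume that the three points are distinct. We claim that, for all $v\in\Lambda$,
\[\delta(z,w)\,\delta(u,v)\lesssim\max\big(\delta(z,u)\,\delta(w,v),\ \delta(w,u)\,\delta(z,v)\big)~.\]
By \eqref{eq:conformal}, an element of $\Gamma$ multiplies the three products by the same factor. So we may assume that $(z,w,u)$ lies in a fixed compact set of distinct triples. The right side is then bounded below and the left side is at most $1$, which proves the claim. It remains to choose $v$ with $\delta(u,v)\geq c_0$.
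\end{proof}

\begin{lemma}\label{lm:zoom}
For all $z\in\Lambda$ and $r\in(0,1]$, there exists $g\in\Gamma$ such that
\begin{equation}\label{eq:zoom}
\rho_g(w)\asymp\frac{\max\big(r,\delta(z,w)\big)^2}{r}\qquad\text{for all }w\in\Lambda~.
\end{equation}
\end{lemma}

\begin{proof}
If $r\geq c_0/(2C_0)$, take the identity. Otherwise, since $\Lambda$ is connected, we can choose $z',z''$ with $\delta(z,z')=r$ and $\delta(z,z'')\geq c_0$. Lemma \ref{lm:triangle} gives $\delta(z',z'')\geq c_0/C_0$. Let $g^{-1}$ send $(z,z',z'')$ into a fixed compact set of distinct triples. By \eqref{eq:conformal},
\[\rho_g(z)\rho_g(z')\asymp r^2~,\qquad\rho_g(z)\rho_g(z'')\asymp1\asymp\rho_g(z')\rho_g(z'')~,\]
hence $\rho_g(z)\asymp\rho_g(z')\asymp r$.

For any $w$, the point $g^{-1}w$ is uniformly far from one of $g^{-1}z$ and $g^{-1}z'$. Applying \eqref{eq:conformal} again, we get $\rho_g(w)\asymp\max(\delta(w,z),\delta(w,z'))^2/r$. By Lemma \ref{lm:triangle}, this maximum is comparable to $\max(r,\delta(z,w))$.
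\end{proof}

We call an element of $\Gamma$ satisfying \eqref{eq:zoom} a \emph{zoom at $(z,r)$}.

\begin{lemma}\label{lm:properties}
Let $g$ be a zoom at $(z,r)$ and let $A\geq1$. The following hold, with constants depending only on $\Gamma$, on $A$ and on the constants in \eqref{eq:zoom}.
\begin{enumerate}
\item $\|g\|\asymp1/r$.
\item If $w,w'\in B(z,Ar)$, then $\delta(g^{-1}w,g^{-1}w')\asymp\delta(w,w')/r$.
\item We have $\delta(g^{-1}w,g^{-1}w')\gtrsim1$ if $w=z$ and $w'\notin B(z,r)$, and also if $w\in B(z,r)$ and $w'\notin B(z,2C_0r)$.
\item If $g'$ is a zoom at $(z',r)$ and $\delta(z,z')\leq Ar$, then $\|g'^{-1}g\|\lesssim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Corollary \ref{cor:span}, the norm of a linear map is comparable to its maximum on the unit lifts of points of $\Lambda$. This gives (1). It also gives (4), because $\rho_g\asymp\rho_{g'}$ on $\Lambda$ by Lemma \ref{lm:triangle}. Items (2) and (3) follow from \eqref{eq:conformal} and \eqref{eq:zoom}. For (3), note that $\delta(w,w')\gtrsim\delta(z,w')$ in both cases.
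\end{proof}

A subset of $\Lambda$ is \emph{$\epsilon$-separated} if $\delta\geq\epsilon$ on its pairs of distinct points. We denote by $N(\epsilon)$ the largest cardinality of such a subset, which is finite by compactness. By (2), an $\epsilon$-separated subset of $B(z,A\epsilon)$ has cardinality bounded in terms of $A$.

\section{A holomorphic period}\label{sc:period}

The goal of this section is the following estimate.

\begin{prop}\label{pr:lower}
For small $\epsilon$, we have $N(\epsilon)\gtrsim\epsilon^{-m}$.
\end{prop}

\subsection{The period of $\Omega$}

Fix $\gamma\in\Gamma$ of infinite order. Let $y$ and $x$ be its attracting and repelling points, so that $\gamma\hat y=\tau\hat y$ and $\gamma\hat x=\tau^{-1}\hat x$ with $|\tau|>1$. In the chart associated to $(x,y)$, it acts by the linear map $\tau^{-1}\gamma_0$, where $\gamma_0=\gamma_{|E}\in\SO(E)$. All eigenvalues of this linear map have modulus less than $1$. It multiplies $q$ by $\tau^{-2}$ and $dz$ by $\tau^{-m}$, so it preserves $\eta$ and $\Omega$.

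Since $\gamma_0$ lies in a Borel subgroup of $\SO(E)$, we can choose $B$ invariant under $\gamma$. Then $\gamma$ acts on $Y$ and the section $s$ is equivariant. Choose a Hermitian norm on $Y$ which $\gamma$ strictly contracts. Let $S$ be its unit sphere and $\Delta$ the closed shell between $S$ and $\gamma S$. It is a fundamental domain for $\gamma$ in $Y^*$.

\begin{lemma}\label{lm:period}
There exists $c>0$ such that every smooth $\gamma$-equivariant map $\sigma:Y^*\to U$ homotopic to $s$ satisfies
\[\left|\int_\Delta\sigma^*\Omega\right|\geq c~.\]
\end{lemma}

\begin{proof}
As $Y^*$ is simply connected, $q\circ\sigma=e^f$ for a smooth function $f$. By equivariance, $f\circ\gamma-f$ is a constant $\ell$ with $e^\ell=\tau^{-2}$. By \eqref{eq:forms} we have $\sigma^*\Omega=\frac12d(f\sigma^*\eta)$, and Stokes' formula gives
\[\int_\Delta\sigma^*\Omega=\frac12\int_S(f-f\circ\gamma)\,\sigma^*\eta=-\frac\ell2\int_S\sigma^*\eta~.\]
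We have $|\ell|\geq2\log|\tau|$. The last integral does not depend on $\sigma$, and it is not zero by Lemma \ref{lm:linking}.
\end{proof}

\subsection{Smoothing the limit set}

We now construct an approximation $\sigma_\epsilon$ of $s$ adapted to the scale $\epsilon$. Let $z_1,\ldots,z_k$ be a maximal $\epsilon$-separated subset of the compact set $s(\Delta)$. Then $k\leq N(\epsilon)$, and the balls $B(z_i,\epsilon)$ cover $s(\Delta)$. Let $g_i$ be a zoom at $(z_i,\epsilon)$.

By Lemma \ref{lm:properties}(3) and the uniform continuity of $\pi$, the two subsets
\[\pi^{-1}\big(g_i^{-1}B(z_i,\epsilon)\big)\qquad\text{and}\qquad\pi^{-1}\big(\Lambda\setminus g_i^{-1}B(z_i,2C_0\epsilon)\big)\]
of $\cF$ are at distance $\gtrsim1$ from each other. So there is a smooth function $\psi_i:\cF\to[0,1]$, equal to $1$ on the first and to $0$ on the second, with $|d\psi_i|\lesssim1$. For an index $\alpha=(i,j)$ with $j\in\Z$, set
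\[z_\alpha=\gamma^jz_i~,\qquad g_\alpha=\gamma^jg_i~,\qquad\varphi_\alpha=\psi_i\circ g_\alpha^{-1}~.\]
We restrict the functions $\varphi_\alpha$ to $Y^*\subset\cF$. If $\varphi_\alpha(a)>0$, then $s(a)\in\gamma^jB(z_i,2C_0\epsilon)$.

For small $\epsilon$, the balls $B(z_i,2C_0\epsilon)$ lie in a fixed compact subset of $\Lambda\setminus\{x,y\}$, and $\gamma$ acts properly on $\Lambda\setminus\{x,y\}$. So the family $(\varphi_\alpha)$ is locally finite, and only the indices with $|j|\leq j_0$ contribute near $\Delta$, for some $j_0$ independent of $\epsilon$. Moreover $\sum_\alpha\varphi_\alpha\geq1$ on $Y^*$. Viewing the $z_\alpha$ as vectors of $E$, we define
\[\chi_\alpha=\frac{\varphi_\alpha}{\sum_\beta\varphi_\beta}~,\qquad\sigma_\epsilon=\sum_\alpha\chi_\alpha\,z_\alpha:Y^*\to E~.\]

This map is smooth and $\gamma$-equivariant, and it converges to $s$ uniformly on $\Delta$ as $\epsilon\to0$. For small $\epsilon$, the affine homotopy from $s$ to $\sigma_\epsilon$ thus stays in a fixed compact subset of $U$ over $\Delta$. By equivariance it stays in $U$ everywhere. Hence Lemma \ref{lm:period} applies to $\sigma_\epsilon$, and $|q\circ\sigma_\epsilon|\gtrsim1$ on $\Delta$.

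\begin{proof}[Proof of Proposition \ref{pr:lower}]
We only consider the indices with $|j|\leq j_0$, whose number is $\lesssim N(\epsilon)$. The corresponding powers of $\gamma$ distort $\delta$ and the norm by bounded factors, so $g_\alpha$ is a zoom at $(z_\alpha,\epsilon)$ with uniform constants.

Let $\Delta_\alpha=\{a\in\Delta\mid\varphi_\alpha(a)>0\}$. These sets cover $\Delta$. Call $\beta$ a \emph{neighbour} of $\alpha$ if $\Delta_\alpha\cap\Delta_\beta\neq\emptyset$. In that case $\delta(z_\alpha,z_\beta)\lesssim\epsilon$, so each index has a bounded number of neighbours. Since $\varphi_\beta\geq0$, the form $d\chi_\beta$ vanishes wherever $\varphi_\beta$ does. On $\Delta_\alpha$ we therefore have $d\sigma_\epsilon=\sum_\beta(z_\beta-z_\alpha)\,d\chi_\beta$ and
\begin{equation}\label{eq:pullback}
\sigma_\epsilon^*dz=\sum_{\beta_1<\cdots<\beta_m}dz\big(z_{\beta_1}-z_\alpha,\ldots,z_{\beta_m}-z_\alpha\big)\ d\chi_{\beta_1}\wedge\cdots\wedge d\chi_{\beta_m}~,
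\end{equation}
where the sums run over the neighbours of $\alpha$, in any fixed order.

We first bound the coefficients. Put $v_l=z_{\beta_l}-z_\alpha$. By \eqref{eq:deltaq} and Lemma \ref{lm:triangle},
\[|\langle v_l,v_{l'}\rangle|=|q(v_l)+q(v_{l'})-q(v_l-v_{l'})|\lesssim\epsilon^2~.\]
The Gram identity \eqref{eq:gram} then gives
\begin{equation}\label{eq:coefficient}
|dz(v_1,\ldots,v_m)|\lesssim\epsilon^m~.
\end{equation}
Note that the Hermitian lengths of the $v_l$ may be much larger than $\epsilon$.

Next we bound the integrals. For a neighbour $\beta$ of $\alpha$, the element $g_\beta^{-1}g_\alpha$ is bounded by Lemma \ref{lm:properties}(4). So $\varphi_\beta\circ g_\alpha$ has bounded differential on $\cF$, and $\chi_\beta\circ g_\alpha$ has bounded differential on $g_\alpha^{-1}\Delta_\alpha\subset g_\alpha^{-1}Y$. Changing variables by $g_\alpha$, we get
\[\int_{\Delta_\alpha}|d\chi_{\beta_1}\wedge\cdots\wedge d\chi_{\beta_m}|\lesssim\mathrm{vol}_m(g_\alpha^{-1}Y)=\mathrm{vol}_m(Y)<\infty~.\]
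The equality holds because the volume of a complex subvariety of a compact K\"ahler manifold depends only on its homology class, and $G$ is connected.

Combining this with \eqref{eq:pullback} and \eqref{eq:coefficient}, and summing over $\alpha$, we find
\[c\leq\left|\int_\Delta\sigma_\epsilon^*\Omega\right|\lesssim\epsilon^mN(\epsilon)~.\qedhere\]
\end{proof}

\section{Volumes of shadows and regular points}\label{sc:volume}

\subsection{The upper estimate}

Let $\lambda$ be the image under $\pi$ of the Riemannian measure of $\cF$. It is a finite measure on $\Lambda$. The next lemma shows that a ball with a large Riemannian diameter has a large measure.

\begin{lemma}\label{lm:shadow}
Let $g$ be a zoom at $(z,r)$. Then
\[\dist(z,w)\lesssim r\,e^{\mu_2(g)}\quad\text{for all }w\in B(z,r)~,\qquad\text{and}\qquad\lambda\big(B(z,r)\big)\gtrsim r^m\,e^{2\mu_2(g)}~.\]
\end{lemma}

\begin{proof}
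We have $e^{\mu_1(g)}\asymp1/r$ by Lemma \ref{lm:properties}(1). It is enough to treat small $r$: for $r$ bounded below, $g$ is bounded and $B(z,r)$ contains a ball of fixed small radius. By the Anosov property, we may then assume that $e^{\mu_2(g)-\mu_1(g)}$ is as small as we need.

Write $g=ktk'$ as in \eqref{eq:cartan} and set $\mu_i=\mu_i(g)$. We use the chart with $\hat y=e_1$ and $\hat x=e_{-1}$. Here $E=A\oplus B$, with $A$ spanned by $e_2,\ldots,e_n$ and $B$ by $e_{-2},\ldots,e_{-n}$. The element $t$ acts on this chart linearly, multiplying $e_{\pm j}$ by $e^{\pm\mu_j-\mu_1}$.

Let $w\in B(z,r)$, and let $\hat u$ be a unit lift of $u=k'g^{-1}w$. Then
\[e^{\mu_1}\asymp\rho_g(w)^{-1}=\|t\hat u\|\leq e^{\mu_1}|\langle\hat u,e_{-1}\rangle|+e^{\mu_2}~,\]
so $|\langle\hat u,e_{-1}\rangle|\gtrsim1$. Thus $k'g^{-1}B(z,r)$ lies in a fixed bounded subset of the chart. Its image under $t$ is $k^{-1}B(z,r)$, which therefore has diameter $\lesssim e^{\mu_2-\mu_1}$. This is the first estimate.

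For the second, note that an element of $\cF$ containing a point close to $g^{-1}z$ is close to an element of $\cF$ containing $g^{-1}z$. By the uniform continuity of $\pi$ and Lemma \ref{lm:properties}(3), its image under $\pi$ then lies in $g^{-1}B(z,r)$. Set $u_0=k'g^{-1}z$. It follows that there is a ball $D\subset A$ centered at $0$, of fixed radius, such that
\[k^{-1}\pi^{-1}\big(B(z,r)\big)\supset\{W\in\cF\mid W\text{ meets }t(u_0+D)\}~.\]

The affine subspaces $W(a,\Sigma)=\{a+\Sigma b+b\mid b\in B\}$, where $a\in A$ and $\Sigma:B\to A$ is skew-symmetric, form a chart of $\cF$. Write $tu_0=a_0+b_0$. Then $W(a,\Sigma)$ meets $t(u_0+D)$ whenever $a\in a_0-\Sigma b_0+tD$. For $\|\Sigma\|\leq1$, these parameters stay in a fixed bounded set, on which the Riemannian measure is comparable to the Lebesgue measure. Since $k$ is an isometry of $\cF$, we conclude that
\[\lambda\big(B(z,r)\big)\gtrsim\mathrm{vol}(tD)\asymp\prod_{j=2}^ne^{2(\mu_j-\mu_1)}\geq e^{-m\mu_1+2\mu_2}~.\qedhere\]
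\end{proof}

\begin{cor}\label{cor:frostman}
There is a non-zero measure $\nu$ on $\Lambda$ such that $\nu(B(z,r))\lesssim r^m$ for all $z$ and $r$.
\end{cor}

\begin{proof}
The balls of radius $\epsilon/C_0$ around the points of an $\epsilon$-separated set are disjoint, so Lemma \ref{lm:shadow} gives $N(\epsilon)\lesssim\epsilon^{-m}$. By Lemma \ref{lm:properties}(2), for $\epsilon\leq r\leq1$, an $\epsilon$-separated subset of $B(z,r)$ thus has $\lesssim(r/\epsilon)^m$ elements.

Let $\nu_\epsilon$ be $\epsilon^m$ times the counting measure of an $\epsilon$-separated set of cardinality $N(\epsilon)$. Its total mass is bounded above, and it is bounded below by Proposition \ref{pr:lower}. Balls are open, so any weak limit of $\nu_\epsilon$ as $\epsilon\to0$ has the required property.
\end{proof}

\subsection{A point of differentiability}

\begin{defi}
A point $z\in\Lambda$ is \emph{$L$-regular} if $\dist(z,w)\leq L\,\delta(z,w)$ for all $w\in\Lambda$.
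\end{defi}

\begin{lemma}\label{lm:regular}
For $L$ large enough, the closed set of $L$-regular points has positive $\nu$-measure.
\end{lemma}

\begin{proof}
Given $L'>0$, let $Z$ be the set of points $z$ such that $\lambda(B(z,r))>L'r^m$ for some $r\in(0,1]$. By Lemma \ref{lm:triangle}, the Vitali covering lemma applies to $\delta$. It provides disjoint balls $B(z_i,r_i)$ satisfying this inequality, such that the balls $B(z_i,Cr_i)$ cover $Z$, where $C$ depends only on $C_0$. The outer $\nu$-measure of $Z$ is thus
\[\lesssim\sum_ir_i^m\leq\lambda(\Lambda)/L'~.\]
Fix $L'$ so large that this outer measure is less than $\nu(\Lambda)$.

If $z\notin Z$, the second estimate of Lemma \ref{lm:shadow} gives $e^{2\mu_2(g)}\lesssim L'$ for the zooms at $(z,r)$, for every $r\in(0,1]$. By the first estimate, $z$ is $L$-regular with $L$ depending only on $L'$.
\end{proof}

\begin{prop}\label{pr:differentiable}
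Take a chart with $x\in\Lambda$. There is an $L$-regular point $z\neq x$ such that $s:Y\to E$ is real differentiable at $p(z)$.
\end{prop}

\begin{proof}
The measure $\nu$ has no atoms, so there is a compact set $R\subset\Lambda\setminus\{x\}$ of $L$-regular points with $\nu(R)>0$. Let $z\in R$, and let $w\in\Lambda\setminus\{x\}$ satisfy $|p(z)-p(w)|\leq1$. Since $s$ is continuous, these points stay in a fixed bounded subset of the chart. As $B$ is isotropic, \eqref{eq:deltaq} and the regularity of $z$ give
\[\delta(z,w)^2\asymp|q(z-w)|\lesssim|p(z)-p(w)|\,|z-w|\lesssim|p(z)-p(w)|\,\delta(z,w)~.\]
Therefore
\begin{equation}\label{eq:lipschitz}
|z-w|\lesssim\delta(z,w)\lesssim|p(z)-p(w)|~.
\end{equation}

By the second inequality and Corollary \ref{cor:frostman}, the image under $s$ of a Euclidean ball of radius $r\leq 1$ centered in $p(R)$ has $\nu$-measure $\lesssim r^m$. Since $\nu(R)>0$ and $Y\simeq\R^m$, the set $p(R)$ has positive Lebesgue measure. By \eqref{eq:lipschitz}, the difference quotients of $s$ are bounded near each point of $p(R)$. Stepanov's theorem \cite[3.1.9]{Federer} states that a map is differentiable at almost every point with this property.
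\end{proof}

\section{Rigidity}\label{sc:rigidity}

\subsection{Zooming in}

Let $y$ be the point given by Proposition \ref{pr:differentiable}. We use the chart associated to $(x,y)$, which differs from the previous one by an affine map. The section $s$ is now differentiable at $0$. The image $T\subset E$ of its differential is a real subspace of dimension $m$, which $p$ maps isomorphically onto $Y$.

\begin{lemma}\label{lm:flat}
There exists $h\in G$ such that $h\Lambda=T\cup\{x\}$.
\end{lemma}

\begin{proof}
Define $d_r\in G$ by $d_r\hat y=r\hat y$, $d_r\hat x=r^{-1}\hat x$ and ${d_r}_{|E}=\mathrm{Id}$. It acts on the chart by $z\mapsto z/r$. Let $g_r$ be a zoom at $(y,r)$. We claim that $h_r=d_rg_r$ stays bounded as $r\to0$.

Write a unit lift of a point $w\in\Lambda$ as $\hat w=\alpha\hat y+\zeta+\beta\hat x$ with $\zeta\in E$, and set $\delta=\delta(y,w)$. We have $|\alpha|\lesssim1$ and $|\beta|\asymp\delta^2$. Since $y$ is regular, we also have $\|\zeta\|\lesssim\dist(y,w)\lesssim\delta$. Hence
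\[\|d_r\hat w\|\lesssim r+\delta+\delta^2/r\lesssim\max(r,\delta)^2/r\asymp\|g_r^{-1}\hat w\|~.\]
This means that $\|h_r\hat u\|\lesssim\|\hat u\|$ for all $u\in\Lambda$, and the claim follows from Corollary \ref{cor:span}.

Let $h\in G$ be a limit of $h_r$ along a sequence $r\to0$. Then $h\Lambda$ is the Hausdorff limit of the sets $h_r\Lambda=d_r\Lambda$, so it contains $x$ and $T$. It is also transverse. Its points other than $x$ therefore lie in the chart, and $p$ is injective on them. Since $p(T)=Y$, they all belong to $T$.
\end{proof}

\subsection{The limit set is a round sphere}

\begin{lemma}\label{lm:round}
There is a real form $V_\R\subset V$ of signature $(2n-1,1)$ such that $h\Lambda=Q\cap\mathbf P(V_\R)$.
\end{lemma}

\begin{proof}
By transversality, $q$ does not vanish on $T\setminus\{0\}$. The set $h\Lambda$ is a smooth submanifold near each point of $T$. The group $h\Gamma h^{-1}$ does not fix $x$, so $h\Lambda$ is also smooth near $x$.

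In the chart associated to $(y,x)$, the set $h\Lambda\setminus\{y\}$ becomes
\[T'=\{-z/q(z)\mid z\in T\setminus\{0\}\}\cup\{0\}~.\]
This is a real cone which is a smooth submanifold at its vertex, hence a real linear subspace. Again $q$ does not vanish on $T'\setminus\{0\}$.

Let $u,v\in T$ be independent over $\C$, and let $P$ be their complex span. The plane $P$ contains an isotropic complex line, which meets $T'$ only at $0$, so $T'\cap P$ has real dimension at most $2$. It follows that $(u+v)/q(u+v)$ is a real linear combination of $u/q(u)$ and $v/q(v)$. Comparing coefficients, we find that $q(u)/q(v)$ is real. Since $m>2$, the space $T$ is not contained in a complex line, so $q(u)/q(v)$ is real for all non-zero $u,v\in T$.

Replacing $(\hat x,\hat y)$ by $(c^{-1}\hat x,c\hat y)$ with $c\in\C^*$ multiplies $T$ by $c$. As $T\setminus\{0\}$ is connected, we may thus assume that $q$ is real and positive definite on $T$. Then $T$ is a real form of $E$, and $V_\R=\R\hat x\oplus T\oplus\R\hat y$ is as required.
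\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:main}]
We may assume that $\Gamma$ is infinite. The inequality follows from Proposition \ref{pr:sphere}. Uniform lattices of $\SO(2n-1,1)$ are $P_1$-Anosov and achieve equality.

Conversely, suppose that equality holds. By Lemma \ref{lm:round}, after conjugating $\Gamma$ we have $\Lambda=Q\cap\mathbf P(V_\R)$. Let $g\in\Gamma$, and let $\bar g$ be its complex conjugate with respect to $V_\R$. The element $g^{-1}\bar g$ fixes every point of $\Lambda$, which is connected and spans $V$. It is therefore scalar, and equal to $\pm\mathrm{Id}$ since it is orthogonal.

If $\bar g=-g$, then $ig$ preserves $V_\R$ and reverses the sign of its quadratic form. This is impossible in signature $(2n-1,1)$. Hence $\Gamma\subset\SO(V_\R)\simeq\SO(2n-1,1)$. Finally, $\Gamma$ is discrete and acts cocompactly on the distinct triples of $\Lambda=\partial_\infty\HH^{2n-1}$, so it is a uniform lattice.
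\end{proof}

\section{Compact Clifford--Klein forms}\label{sc:clifford}

We number the simple roots of $\SO(8,\C)$ so that $\alpha_1$ corresponds to isotropic lines, and $\alpha_3,\alpha_4$ to the two families of isotropic $4$-planes. We need the following case of the corank one theorem of Kassel and Tholozan \cite[Section 1.4 and Table 2, case $\mathrm{III}_1$]{KT}.

\begin{theorem}[Kassel--Tholozan]\label{tm:kt}
Let $\Gamma\subset\SO(8,\C)$ be a discrete subgroup acting properly discontinuously and cocompactly on $\SO(8,\C)/\SO(7,\C)$. Then $\Gamma$ is Gromov hyperbolic, its boundary has covering dimension $6$, and it is Anosov with respect to $\alpha_3$ or to $\alpha_4$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{tm:sphere}]
We may assume that $\Gamma\subset\SO(8,\C)$. After conjugating in $\O(8,\C)$, Theorem \ref{tm:kt} shows that $\Gamma$ is Anosov with respect to $\alpha_4$. Let $\widetilde\Gamma$ be its preimage in $\Spin(8,\C)$, and let $\theta$ be a triality automorphism of $\Spin(8,\C)$ sending $\alpha_4$ to $\alpha_1$.

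The image of $\theta(\widetilde\Gamma)$ in $\SO(8,\C)$ is $P_1$-Anosov. Its boundary is that of $\Gamma$, so its virtual cohomological dimension is $7$. By Theorem \ref{tm:main} with $n=4$, it is conjugate to a uniform lattice of $\SO(7,1)$. A finite index subgroup of $\widetilde\Gamma$ is thus conjugate to a uniform lattice of $\theta^{-1}(\Spin(7,1))$. The composition of $\theta^{-1}$ with the projection to $\SO(8,\C)$ is a half-spin representation, which concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:classification}]
After rescaling, $M=\Gamma\backslash\bS^N_\C$, and $N\in\{3,7\}$ by \cite{KMT}. For $N=3$ we have $\bS^3_\C\simeq\SL(2,\C)$, and the description is that of \cite{Kassel,GK}. For $N=7$, we apply Theorem \ref{tm:sphere} and pass to a torsion-free subgroup of finite index. The projection
\[\Gamma\backslash\Spin(7,1)/\mathrm G_2\longrightarrow\Gamma\backslash\Spin(7,1)/\Spin(7)=\Gamma\backslash\HH^7\]
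is then a fiber bundle with fiber $\Spin(7)/\mathrm G_2=\bS^7$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:domain}]
If $\Gamma$ is conjugate to a uniform lattice of $\SO(2n-1,1)$, then $\mathcal D_\Gamma$ is empty by Proposition \ref{pr:sphere}. Conversely, suppose that $\mathcal D_\Gamma$ is empty, and take a chart with $x\in\Lambda$. Every $W_a$ contains a point of $\Lambda\setminus\{x\}$, so $p:\Lambda\setminus\{x\}\to Y$ is a continuous bijection. By Baire's theorem, some compact subset of $\Lambda\setminus\{x\}$ has an image with non-empty interior. Hence $\dim\Lambda=m$, and Theorem \ref{tm:main} applies.
\end{proof}

\end{document}
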